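# The Fyodorov–Bouchaud formula for the whole chaos measure, in every phase, on the circle and the interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact law of Gaussian multiplicative chaos (GMC), as a random measure, on the circle with a Fisher–Hartwig weight and on the interval with a Jacobi weight. The result holds for every $\gamma>0$, where for $\gamma>2$ the chaos is the KPZ-dual atomic measure. It contains the Fyodorov–Bouchaud formula and the Chhaibi–Najnudel theorem, and it proves the extension to $\beta<2$ that Chhaibi and Najnudel conjectured.

## 1. Introduction

### 1.1 Previous results

Let $Y$ be the total mass of GMC on the unit circle, with $0<\gamma<2$. Remy [R] proved the conjecture of Fyodorov and Bouchaud [FB]:
$$\mathbb E\,Y^q=\frac{\Gamma(1-q\gamma^2/4)}{\Gamma(1-\gamma^2/4)^{q}},\qquad q<4/\gamma^2. \tag{1}$$
This has been strengthened in two directions.

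* **Other masses.** Remy and Zhu computed the law of the subcritical total mass on the interval with insertions at the endpoints [RZ1], and on the circle with one insertion [RZ2]. Ang, Remy and Sun [ARS] obtained the joint law of boundary length and bulk area. These results concern finitely many masses.
* **The whole measure.** Chhaibi and Najnudel [CN] proved that for $\gamma\le2$ the normalized chaos on the circle is the measure $\mu^\beta$, $\beta=8/\gamma^2\geq 2$. This measure has independent rotation-invariant Verblunsky coefficients with $|\alpha_{k-1}|^2\sim\mathrm{Beta}(1,\beta k/2)$. They also expressed $Y$ as a product over these coefficients.

For $\beta<2$, Chhaibi and Najnudel conjectured that $\mu^\beta$ is closely related to the KPZ-dual measure of [BJRV]; see the discussion after their main theorem. To my knowledge this has remained open. The recent paper [LNPZ] records the identification only for $\beta\ge2$.

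### 1.2 Setting

Put $\kappa=4/\gamma^2=\beta/2$. Let $K$ be either the circle $\mathbb T$, with $\sigma=d\omega/2\pi$, or the interval $I=[-2,2]$, with $\sigma=dx/\pi$. Let $K^\circ$ be $\mathbb T\setminus\{1\}$ or $(-2,2)$ respectively. With independent standard Gaussians $\xi_k,\xi'_k$, set
$$X(e^{i\omega})=\sum_{k\ge1}\sqrt{\tfrac2k}\,(\xi_k\cos k\omega+\xi_k'\sin k\omega)\ \text{ on }\mathbb T,\qquad X(2\cos\omega)=\sum_{k\ge1}\tfrac{2}{\sqrt k}\,\xi_k\cos k\omega\ \text{ on }I.$$
In both cases the covariance is $-2\log|x-x'|$. Define
$$G_g=\lim_{\varepsilon\to0}e^{\sqrt gX_\varepsilon-\frac g2\mathbb EX_\varepsilon^2}\,\sigma\quad(0<g<1),\qquad G_1=\lim_{g\uparrow1}\frac{G_g}{1-g}.$$

**The chaos.** For $\kappa\ge1$ put $M_\kappa=G_{1/\kappa}$. For $\kappa<1$ put $M_\kappa=\sum_i\eta_i\delta_{x_i}$, where, given $G_\kappa$, the points $(x_i,\eta_i)$ form a Poisson process of intensity $G_\kappa(dx)\,\kappa\eta^{-1-\kappa}d\eta$. Up to a constant, this is the dual measure of [BJRV].

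**The weights.** On $\mathbb T$ the parameter is $d=\delta\in\mathbb C$, and
$$w_d(z)=(1-z)^{\bar\delta}(1-\bar z)^{\delta}=|1-z|^{2\Re\delta}e^{(\omega-\pi)\Im\delta},\qquad z=e^{i\omega},\ 0<\omega<2\pi .$$
On $I$ the parameter is $d=(a,b)\in\mathbb R^2$, and $w_d(x)=(2-x)^a(2+x)^b$. The *exponents* of $d$ are $2\Re\delta$, respectively $a$ and $b$. We call $d$ *admissible* if its exponents exceed $-1-1/\kappa$.

**The coordinates.** We identify a measure on $I$ with its conjugation-symmetric lift to $\mathbb T$ under $x=z+1/z$. The monic orthogonal polynomials of a measure on $\mathbb T$ satisfy $\Phi_{k+1}=z\Phi_k-\bar\alpha_k\Phi_k^*$. The deformed Verblunsky coefficients of [BNR] are $\zeta_k=1-\Phi_k(1)/\Phi_{k-1}(1)$ for $k\ge1$. They satisfy
$$\bar\alpha_{k-1}=\zeta_k\prod_{j<k}\frac{1-\zeta_j}{1-\bar\zeta_j}. \tag{2}$$
For a measure on $I$, $\zeta_k=\alpha_{k-1}$ is real.

For admissible $d$ and $q\le0$, let $V(\kappa,q,d)$ be the law of the random probability measure on $K$ whose $\zeta_k$ are independent, with densities proportional to
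$$\begin{aligned}&(1-|\zeta|^2)^{\kappa k-q-1}(1-\zeta)^{\kappa\bar\delta}(1-\bar\zeta)^{\kappa\delta}&&\text{on the unit disc, if }K=\mathbb T,\\ &(1-\zeta)^{s_k-q-1}(1+\zeta)^{s'_k-q-1}&&\text{on }(-1,1),\text{ if }K=I.\end{aligned}\tag{3}$$
Here
$$s_{2j-1}=\kappa(j+a)+1,\quad s'_{2j-1}=\kappa(j+b)+1,\quad s_{2j}=\kappa(j+1+a+b)+2,\quad s'_{2j}=\kappa j .$$

### 1.3 Results

**Theorem.** *Let $K\in\{\mathbb T,I\}$, let $\kappa>0$, and let $d$ be admissible. Put $m=w_dM_\kappa$, $Y=m(K)$ and $\mu=m/Y$.*

*(i) The measure $\mu$ has law $V(\kappa,0,d)$.*

*(ii) Almost surely,*
$$Y=c_\kappa\lim_{n\to\infty}n^{-1/\kappa}\prod_{k=1}^n(1-|\zeta_k|^2)^{-1}.$$
*For $\kappa>1$, $c_\kappa=1/\Gamma(1-1/\kappa)$. For $\kappa\le1$, $c_\kappa=1$ on $\mathbb T$ and $c_\kappa=2^{1/\kappa-1}$ on $I$.*

*(iii) For every real $q<q_*$,*
$$\mathbb E\,Y^q=c_\kappa^{\,q}\lim_{n\to\infty}n^{-q/\kappa}\prod_{k=1}^n\frac{\Lambda_k(q)}{\Lambda_k(0)},$$
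*where*
$$\begin{aligned}\Lambda_k(q)&=\frac{\Gamma(\kappa k-q)\,\Gamma(\kappa k-q+1+2\kappa\Re\delta)}{|\Gamma(\kappa k-q+1+\kappa\delta)|^2},& q_*&=\min(\kappa,\ \kappa+1+2\kappa\Re\delta)&&\text{on }\mathbb T,\\ \Lambda_k(q)&=4^{-q}\,\frac{\Gamma(s_k-q)\Gamma(s_k'-q)}{\Gamma(s_k+s_k'-2q)},& q_*&=\min(\kappa,s_1,s_1')&&\text{on }I.\end{aligned}$$

On $\mathbb T$ with $\delta=0$ we have $\Lambda_k(q)=1/(\kappa k-q)$, so (iii) reads $\mathbb EY^q=c_\kappa^q\,\Gamma(1-q/\kappa)$. For $\kappa>1$ this is (1).

**Corollary A (the Chhaibi–Najnudel conjecture).** *For $0<\beta<2$, the measure $\mu^\beta$ has the law of the normalized dual chaos $M_{\beta/2}/M_{\beta/2}(\mathbb T)$. Consequently*
$$\mu^\beta\overset{\rm law}{=}\sum_iP_i\,\delta_{z_i}.$$
*Here the $z_i$ are conditionally i.i.d. samples from a copy of $\mu^{4/\beta}$, and $(P_i)$ is an independent Poisson–Dirichlet $\mathrm{PD}(\beta/2,0)$ sequence.*

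The second corollary identifies the spectral measure of the infinite Dumitriu–Edelman matrix studied in [BFS]. For $g\le 1$, let $G_g^{\mathbb R}$ be $(1+y^2)^{1+g}$ times the image of the circle chaos $G_g$ under $y=\tan(\omega/2)$. Define $M^{\mathbb R}_\kappa$ from these measures as above.

**Corollary B.** *Let $\beta>0$. Consider the semi-infinite Jacobi matrix with independent entries, $N(0,1)$ on the diagonal and $\chi_{\beta j}/\sqrt2$, $j\geq1$, off the diagonal. Its spectral measure at the first basis vector has the law of $e^{-y^2/\beta}M^{\mathbb R}_{\beta/2}(dy)$, normalized to mass one.*

**What is new.** The case $K=\mathbb T$, $\delta=0$, $\kappa\ge1$ is [CN]. The subcritical law of $Y$ alone is in [R, RZ1, RZ2], for real $\delta$ in the case of the circle. The main new statements are:

* the law of the whole measure for all $\gamma>2$;
* the law of the whole measure on the interval and on the line, in every phase.

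The theorem also allows a combined root and jump singularity on the circle. The proof uses none of [R, RZ1, RZ2, CN].

**Method.** The chaos satisfies the loop equations of a $\beta$-ensemble with negative $\beta$ and a non-integer number of particles. These equations have a duality, and generically they have at most one solution. We find that solution by rational continuation of the Killip–Nenciu matrix models. Such continuation and duality appear non-rigorously in the replica computations of [FLR, FL]. The $\beta\leftrightarrow4/\beta$ duality for ensembles is classical; see [D].

## 2. Quoted facts

We write $m(f)=\int f\,dm$.

**(F1) Subcritical chaos** [B, RV, RZ1]. For $g<1$, the mollified measures converge vaguely in probability to $G_g$. Truncating the series for $X$ gives the same limit. The measure $G_g$ has no atoms, and the mass of any interval has all negative moments. The measure $w_dG_g$ is a.s. finite when the exponents of $d$ exceed $-1-g$.

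**(F2) Critical chaos** [APS], [P, §3]. The limit defining $G_1$ exists in probability, vaguely on $K^\circ$. We use this only for $\kappa=1$.

**(F3) Orthogonal polynomials** [S, Ch. 1]. Probability measures on $\mathbb T$ with infinite support correspond homeomorphically to sequences $(\alpha_k)$ in the open disc. Each moment is a universal polynomial in finitely many $\alpha_k,\bar\alpha_k$. For a finite measure $m$,
$$E_n(m):=\min_{P\text{ monic of degree }n}m(|P|^2)=m(1)\prod_{k\le n}(1-|\zeta_k|^2).$$
The Gram determinant of $1,z,\dots,z^{n-1}$ is $T_n(m)=\prod_{j<n}E_j(m)$.

**(F4) Matrix models** [KN, Theorem 2 and §§4–5], [BNR, §3]. Let $\theta>0$, let $N\geq 2$ be an integer, and let $d'$ have positive exponents. Let $(x_1,\dots,x_N)\in K^N$ have density proportional to
$$\prod_{i<j}|x_i-x_j|^{2\theta}\prod_i w_{d'}(x_i). \tag{4}$$
Let $(\pi_i)$ be an independent Dirichlet$(\theta,\dots,\theta)$ vector. Then the coefficients $\zeta_1,\dots,\zeta_{N-1}$ of $\sum_i\pi_i\delta_{x_i}$ are independent. Their densities are given by (3) with
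$$(\kappa,q,d)=(-\theta,\,-\theta N,\,-d'/\theta). \tag{5}$$

## 3. Loop equations

On $\mathbb T$ put $y=z$ and $S=\mathbb Z$. On $I$ put $y=(2-x)/4$ and $S=\mathbb Z_{\ge0}$. Let
$$\varphi_t=\sum_{k\in S\setminus\{0\}}t_ky^k .$$
Fix real numbers $\theta\ne0$ and $N$, and a parameter $d$. On formal power series in $t$, write $\partial_k=\partial/\partial t_k$ for $k\ne0$, and let $\partial_0$ be multiplication by $N$. For $n\in S$ define
$$Q_n=\sum_{\substack{i+j=n\\ i,j\ge0}}\partial_i\partial_j\quad(n\ge0),\qquad Q_n=-\sum_{\substack{i+j=n\\ i,j<0}}\partial_i\partial_j\quad(n<0),$$
$$R_n=\theta Q_n+(1-\theta)(n+1)\partial_n+\sum_kkt_k\partial_{k+n},$$
$$L_n=R_n-R_{n+1}+u\,\partial_n-(u+v)\,\partial_{n+1}.$$
Here $(u,v)=(a,b)$ on $I$, and $(u,v)=(-\delta-1-\theta(N-1),\ \delta+\bar\delta)$ on $\mathbb T$.

We say that $Z$ *solves* $\mathrm{LE}(\theta,N,d)$ if $Z(0)=1$ and $L_nZ=0$ for all $n\in S$. Each coefficient of $L_nZ$ involves only finitely many coefficients of $Z$.

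**Lemma 1 (duality).** *If $Z$ solves $\mathrm{LE}(\theta,N,d)$, then $t\mapsto Z(-\theta t)$ solves $\mathrm{LE}(1/\theta,-\theta N,-d/\theta)$.*

*Proof.* Under this substitution every $\partial_k$, including $\partial_0$, is multiplied by $-\theta$. The terms $t_k\partial_{k+n}$ are unchanged. Since $\theta^{-1}\theta^2=\theta$ and $-\theta(1-1/\theta)=1-\theta$, each $R_n$ is unchanged. In both geometries $(u,v)$ becomes $(-u/\theta,-v/\theta)$. Hence $L_n$ is unchanged. ∎

**Lemma 2 (uniqueness).** *Fix $\theta\neq0$ and $d$. For all but countably many $N$, the system $\mathrm{LE}(\theta,N,d)$ has at most one solution.*

*Proof.* For a finite multiset $\lambda$ in $S\setminus\{0\}$, let $D_\lambda=\partial_\lambda Z(0)$. Call $|\lambda|=\sum_{k\in\lambda}|k|$ its weight. There are finitely many $\lambda$ of each weight.

For each nonempty $\lambda$ choose an element $r$ and write $\lambda=\lambda'\cup\{r\}$. Consider the equation $\partial_{\lambda'}L_nZ(0)=0$, with $n=r-1$ if $r>0$ and $n=r$ if $r<0$. It involves only coefficients of weight at most $|\lambda|$. Those of weight exactly $|\lambda|$ come from $-R_r-(u+v)\partial_r$ if $r>0$, and from $R_r+u\partial_r$ if $r<0$.

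In these top-weight terms, $N$ appears only in the summand $2N\partial_r$ of $Q_r$ (for $r>0$) and in $u$ (on $\mathbb T$). The term $t_{-r}\partial_0$ contributes only to lower weight. So the $N$-dependent top-weight part is $-c\theta ND_\lambda$, with $c=2$ on $I$ and $c=1$ on $\mathbb T$.

Thus the vector $D^{(\ell)}$ of coefficients of weight $\ell$ satisfies
$$(B_\ell-c\theta N\,\mathrm{Id})\,D^{(\ell)}=\text{a function of the coefficients of lower weight},$$
where the square matrix $B_\ell$ does not depend on $N$. For each $\ell$ the matrix on the left is singular for only finitely many $N$. Induction on $\ell$ finishes the proof. ∎

We next relate these equations to integration by parts. Use the real coordinate $x=\omega\in(0,2\pi)$ on $\mathbb T$, and $x\in(-2,2)$ on $I$. The covariance of $X$ is then $C(x-x')$, with $C(s)=-2\log|2\sin(s/2)|$ or $C(s)=-2\log|s|$ respectively.

**Lemma 3.** *Let $Z(0)=1$, and let $Z$ be holomorphic near $0$ in each finite set of variables. Suppose that for every small, finitely supported $t$ with $\varphi_t$ real, there are finite signed measures $\rho_1$ on $K^\circ$ and $\rho_2$ on $(K^\circ)^2$ with the following two properties.*

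*(a) For $k,l\in S$,*
$$\int y^kd\rho_1=\partial_kZ,\qquad \iint y^ky'^{\,l}d\rho_2=(\partial_k\partial_l-\partial_{k+l})Z.$$

*(b) With $W=w_de^{\varphi_t}$,*
$$\int\Big(h'+h\frac{W'}W\Big)d\rho_1-\frac\theta2\iint\big(h(x)-h(x')\big)C'(x-x')\,d\rho_2=0 \tag{6}$$
*for every $C^1$ function $h$ on the closed coordinate interval that vanishes at both ends.*

*Then $Z$ solves $\mathrm{LE}(\theta,N,d)$.*

*Proof.* Let $H(y)=y^{n+1}(1-y)$, and define $h$ by $h\,\frac{d}{dx}=H\frac{d}{dy}$. Complex $h$ is allowed by linearity. We claim that (6) becomes
$$\int\Big[H_y+H\Big(\frac uy-\frac v{1-y}+(\varphi_t)_y\Big)\Big]d\rho_1+\theta\iint\frac{H(y)-H(y')}{y-y'}\,d\rho_2=0. \tag{7}$$
On $I$ this is an affine change of variable.

On $\mathbb T$ we have $h=-iH/y$. Hence $h'=H_y-H/y$ and $hw_d'/w_d=H\cdot\big(-\delta/y-v/(1-y)\big)$. Also $C'(x-x')=-i(y+y')/(y-y')$, so
$$-\tfrac12\big(h(x)-h(x')\big)C'(x-x')=\frac{H(y)-H(y')}{y-y'}-\frac12\Big(\frac{H(y)}y+\frac{H(y')}{y'}\Big).$$
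By (a), both marginals of $\rho_2$ equal $(N-1)\rho_1$. This gives (7) with $u=-\delta-1-\theta(N-1)$.

Finally, (a) gives
$$\iint\frac{y^{n+1}-y'^{\,n+1}}{y-y'}\,d\rho_2=\big(Q_n-(n+1)\partial_n\big)Z .$$
So (7) says that $L_nZ(t)=0$. A holomorphic function that vanishes whenever $\varphi_t$ is real has zero Taylor series. ∎

## 4. The laws $V(\kappa,q,d)$

Binomial expansion and Gauss's summation formula give, for $s>0$ and $\Re(s+1+A+B)>0$,
$$\int_{|\zeta|<1}(1-|\zeta|^2)^{s-1}(1-\zeta)^A(1-\bar\zeta)^B\,d^2\zeta=\frac{\pi\,\Gamma(s)\Gamma(s+1+A+B)}{\Gamma(s+1+A)\Gamma(s+1+B)}. \tag{8}$$
Put $\Pi_n=n^{-1/\kappa}\prod_{k\le n}(1-|\zeta_k|^2)^{-1}$.

**Lemma 4.** *Under $V(\kappa,0,d)$, $\Pi_n$ converges a.s. to some $\Pi\in(0,\infty)$. For $q<q_*$,*
$$\mathbb E\,\Pi^q=\lim_n n^{-q/\kappa}\prod_{k\le n}\frac{\Lambda_k(q)}{\Lambda_k(0)}.$$
*For $q<0$, the law $V(\kappa,q,d)$ has density $\Pi^q/\mathbb E\Pi^q$ with respect to $V(\kappa,0,d)$.*

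*Proof.* By (8) or the beta integral, $\mathbb E(1-|\zeta_k|^2)^{-q}=\Lambda_k(q)/\Lambda_k(0)$. We use the expansion
$$\log\Gamma(s-q)-\log\Gamma(s)=-q\log s+\frac{q(q+1)}{2s}+O(|s|^{-2}),$$
together with $s_k,s_k'=\kappa k/2+O(1)$. In both geometries it gives
$$\log\frac{\Lambda_k(q)}{\Lambda_k(0)}=\frac q{\kappa k}+O(k^{-2}), \tag{9}$$
locally uniformly in the parameters. So $\mathbb E\Pi_n^q$ has a finite positive limit for each $q<q_*$.

The martingale $\Pi_n^q/\mathbb E\Pi_n^q$ is therefore bounded in $L^r$ for some $r>1$, and it converges a.s. and in $L^1$. Its limit has mean one, so it is a.s. positive by Kolmogorov's zero–one law. For $q<0$, this martingale is the density of $V(\kappa,q,d)$ on the $\sigma$-field generated by $\zeta_1,\dots,\zeta_n$. ∎

**Proposition 5.** *Let $q<0$ and $\nu\sim V(\kappa,q,d)$. Then $Z(t)=\mathbb E\,\nu(e^{\varphi_t})^q$ solves $\mathrm{LE}(-1/\kappa,q,d)$.*

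*Proof.* **Step 1: rationality.** By (F3), each Taylor coefficient of $Z$ is a finite combination of expectations of monomials in the $\alpha_k,\bar\alpha_k$, with coefficients polynomial in $q$. On $I$ these expectations are products of moments of beta laws.

On $\mathbb T$, (2) writes each monomial as a linear combination of products over $k$ of terms $(1-\zeta_k)^i(1-\bar\zeta_k)^j$, with $i,j\in\mathbb Z$ and $i+j\ge0$. Put $s=\kappa k-q$ and $(x)_i=\Gamma(x+i)/\Gamma(x)$. Then (8) gives
$$\mathbb E(1-\zeta_k)^i(1-\bar\zeta_k)^j=\frac{(s+1+2\kappa\Re\delta)_{i+j}}{(s+1+\kappa\bar\delta)_i\,(s+1+\kappa\delta)_j}.$$

So in both cases each Taylor coefficient is a rational function of $\kappa$, $q$ and the two real coordinates of $d$. The formula is valid, with nonzero denominator, whenever the finitely many densities (3) involved are integrable. This is true for either sign of $\kappa$.

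Each scalar equation of $\mathrm{LE}(-1/\kappa,q,d)$ is thus an identity between rational functions. It suffices to check it at the points (5), for $\theta>1$, $d'$ with positive exponents, and all large integers $N$. Indeed, a polynomial vanishing at all these points is zero.

**Step 2: the points (5).** Let $(x_i)$ have law (4), and put $Z_0(t)=\mathbb E\prod_ie^{\varphi_t(x_i)}$. Define
$$\rho_1=\mathbb E\Big[\prod_le^{\varphi_t(x_l)}\sum_i\delta_{x_i}\Big],\qquad\rho_2=\mathbb E\Big[\prod_le^{\varphi_t(x_l)}\sum_{i\ne j}\delta_{(x_i,x_j)}\Big].$$
Property (a) of Lemma 3 is immediate. Property (b), with $W=w_{d'}e^{\varphi_t}$, is the identity
$$\sum_i\int\frac{\partial}{\partial x_i}\Big[h(x_i)\prod_lW(x_l)\prod_{j<l}e^{-\theta C(x_j-x_l)}\Big]dx_1\cdots dx_N=0 .$$
Hence $Z_0$ solves $\mathrm{LE}(\theta,N,d')$.

Now let $\nu=\sum\pi_i\delta_{x_i}$ as in (F4). The classical Dirichlet (Markov–Krein) identity $\mathbb E(\sum_i\pi_if_i)^{-\theta N}=\prod_if_i^{-\theta}$ gives
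$$\mathbb E\,\nu(e^{\varphi_t})^{-\theta N}=Z_0(-\theta t).$$
By Lemma 1 this solves $\mathrm{LE}(1/\theta,-\theta N,-d'/\theta)$, which is $\mathrm{LE}(-1/\kappa,q,d)$ at the point (5). For large $N$, (F4) shows that the coefficients occurring in a given scalar equation are the rational functions of Step 1. ∎

## 5. The law of the normalized chaos for $\kappa\neq1$

**Proposition 6.** *Let $0<g<1$ and $p<0$, and let the exponents of $d$ exceed $-1-g$. Then*
$$Z(t)=\frac{\mathbb E\,G_g(w_de^{\varphi_t})^p}{\mathbb E\,G_g(w_d)^p}$$
*solves $\mathrm{LE}(-g,p,d)$.*

*Proof.* Let $\varphi_t$ be real, $W=w_de^{\varphi_t}$ and $M=WG_g$. Let $h$ be as in Lemma 3. Then $f=h'+hW'/W$ and the kernel $(h(x)-h(x'))C'(x-x')$ are bounded. We first show that, for $F\in C_c^1(0,\infty)$,
$$\mathbb E\Big[F(M(1))\,M(f)+\frac g2F'(M(1))\iint\big(h(x)-h(x')\big)C'(x-x')\,M(dx)M(dx')\Big]=0. \tag{10}$$

Suppose first that $h$ has compact support in $K^\circ$. Choose $U\in C_c^1(K^\circ)$ with $0\le U\le W$ and $U=W$ near the support of $h$. Mollify $X$ at scale $\varepsilon$ with a smooth, even, compactly supported kernel. On the support of $U$, the covariance of $X_\varepsilon$ is $C_\varepsilon(x-x')$, where $C_\varepsilon$ is smooth and even. Moreover $|C_\varepsilon'(s)|\le c/|s|$ uniformly in $\varepsilon$, and $C'_\varepsilon\to C'$ locally uniformly away from $0$.

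Put $M_\varepsilon=Ue^{\sqrt gX_\varepsilon-gC_\varepsilon(0)/2}\sigma$ and
$$\psi(x)=\mathbb E\,F\Big(\int e^{gC_\varepsilon(x-x')}M_\varepsilon(dx')\Big).$$
Apply Girsanov's theorem, integrate by parts, and apply Girsanov's theorem again:
$$\begin{aligned}\mathbb E\big[F(M_\varepsilon(1))M_\varepsilon(f)\big]&=\int(hU)'\psi\,d\sigma=-\int hU\psi'\,d\sigma\\&=-g\,\mathbb E\Big[F'(M_\varepsilon(1))\iint h(x)C_\varepsilon'(x-x')\,M_\varepsilon(dx)M_\varepsilon(dx')\Big].\end{aligned}$$
Since $C_\varepsilon'$ is odd, symmetrizing gives (10) with $M_\varepsilon,C_\varepsilon$ in place of $M,C$.

The symmetrized kernels are uniformly bounded and converge locally uniformly off the diagonal. The limit measure $UG_g$ has no atoms. So the double integrals converge in probability. Since $F$ has compact support, bounded convergence gives (10) for $UG_g$. Letting $U\uparrow W$ gives (10) for $M$.

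For general $h$, multiply it by cutoffs that vanish within distance $r$ of the endpoints, equal $1$ beyond distance $2r$, and have derivative $O(1/r)$. Because $h$ vanishes at the endpoints, the products are uniformly Lipschitz on $K$. The corresponding functions $f$ and kernels therefore converge boundedly as $r\to0$. This proves (10).

Now take $F(s)=s^{p-1}\chi(R^{-1}\log s)$, where $\chi$ is a smooth bump equal to $1$ near $0$, and let $R\to\infty$. Both terms in (10) are bounded by a constant times $M(1)^p$, which is integrable by (F1). So (10) holds for $F(s)=s^{p-1}$. This is (6) with $\theta=-g$ and
$$\rho_1=\frac{p\,\mathbb E[M(1)^{p-1}M]}{\mathbb E\,G_g(w_d)^p},\qquad\rho_2=\frac{p(p-1)\,\mathbb E[M(1)^{p-2}M\otimes M]}{\mathbb E\,G_g(w_d)^p}.$$
For small complex $t$, the ratio $G_g(w_de^{\varphi_t})/G_g(w_d)$ is uniformly close to $1$. So $Z$ is holomorphic, and differentiating under the expectation gives (a) with $N=p$. Lemma 3 applies. ∎

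**Proof of (i) for $\kappa\ne1$.** For $q<0$ put $Z_q(t)=\mathbb E\,m(e^{\varphi_t})^q/\mathbb EY^q$. We claim that $Z_q$ solves $\mathrm{LE}(-1/\kappa,q,d)$. For $\kappa>1$ this is Proposition 6.

For $\kappa<1$, the exponents of $w_d^\kappa=w_{\kappa d}$ exceed $-1-\kappa$. For positive continuous $f$, the Poisson exponential formula gives
$$\mathbb E\big[e^{-\lambda m(f)}\mid G_\kappa\big]=\exp\big(-\Gamma(1-\kappa)\lambda^\kappa G_\kappa(w_{\kappa d}f^\kappa)\big).$$
In particular $0<Y<\infty$ a.s. Integrating against $\lambda^{-q-1}d\lambda$ gives
$$\mathbb E\,m(f)^q=\Gamma(1-\kappa)^{q/\kappa}\,\frac{\Gamma(1-q/\kappa)}{\Gamma(1-q)}\;\mathbb E\,G_\kappa(w_{\kappa d}f^\kappa)^{q/\kappa}. \tag{11}$$
So $Z_q(t)=Z(\kappa t)$, where $Z$ solves $\mathrm{LE}(-\kappa,q/\kappa,\kappa d)$ by Proposition 6. Lemma 1 now proves the claim.

Let $\mathbb P_q=Y^q\,\mathbb P/\mathbb EY^q$, and let $\nu\sim V(\kappa,q,d)$. By Proposition 5 and Lemma 2, for all but countably many $q<0$ the series $\mathbb E_q\,\mu(e^{\varphi_t})^q$ and $\mathbb E\,\nu(e^{\varphi_t})^q$ coincide. Call such $q$ *good*.

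Both expressions are real-analytic along lines of real $\varphi_t$, so they agree for all real $\varphi_t$. By homogeneity and uniform approximation, $\mathbb E_q\,\mu(f)^q=\mathbb E\,\nu(f)^q$ for every positive continuous $f$.

Take $f=1+s\phi$ and expand in $s$. Since $\binom qn\ne0$ for all $n$, the bounded variables $\mu(\phi)$ and $\nu(\phi)$ have the same moments, for every real continuous $\phi$. Hence
$$\text{for good }q,\text{ the law of }\mu\text{ under }\mathbb P_q\text{ is }V(\kappa,q,d). \tag{12}$$
Let $q\uparrow0$ along good values. Dominated convergence and Lemma 4 give (i). ∎

## 6. The total mass for $\kappa\ne1$

Define $A(m)=\lim_n n^{1/\kappa}E_n(m)$ whenever the limit exists. By (i), (F3) and Lemma 4, for the chaos it exists a.s. and equals $Y/\Pi\in(0,\infty)$. We must show that $A(m)=c_\kappa$. Part (iii) then follows from Lemma 4.

By (12) and Lemma 4, $\mathbb E[Y^q\mid\mu]=\Pi^q\,\mathbb EY^q/\mathbb E\Pi^q$ for good $q$. Hence
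$$\mathbb E\,A(m)^q=\frac{\mathbb EY^q}{\mathbb E\Pi^q}\qquad\text{for good }q. \tag{13}$$

The next lemma is a simple form of the relative Szegő theorem.

**Lemma 7.** *Let $m,m'$ be finite measures on $\mathbb T$ for which $A(m)$ and $A(m')$ exist in $(0,\infty)$. If $m'\le e^\phi m$ with $\phi$ continuous, then*
$$A(m')\le A(m)\exp\int\phi\,\frac{d\omega}{2\pi}.$$

*Proof.* Let $\psi_j$ be the orthonormal polynomials of $m'$. Since $E_{j+1}(m')/E_j(m')\to1$, the Verblunsky coefficients of $m'$ tend to $0$. The recursion
$$z\psi_j=(1-|\alpha_j|^2)^{1/2}\psi_{j+1}+\bar\alpha_j\psi_j^*$$
then gives $\|z^k\psi_j-\psi_{j+k}\|_{L^2(m')}\to0$ for each fixed $k\geq1$. So $\int z^k|\psi_j|^2dm'\to0$, which means that $|\psi_j|^2m'\to d\omega/2\pi$ weakly.

Next,
$$\frac{T_n(m)}{T_n(m')}\ge\det\Big(\int\psi_i\bar\psi_je^{-\phi}dm'\Big)_{i,j<n}\ge\exp\Big(-\sum_{j<n}\int\phi\,|\psi_j|^2dm'\Big).$$
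For the second inequality, diagonalize the matrix by a unitary change of basis and apply Jensen's inequality to each eigenvalue. The sum $\sum_{j<n}|\psi_j|^2$ is unchanged by that change of basis.

Take $n$-th roots. The left side tends to $A(m)/A(m')$, and the right side tends to $\exp(-\int\phi\,d\omega/2\pi)$. ∎

**Step 1: $A(w_dM_\kappa)$ does not depend on $d$.** On the circle each $\log w_d$ has mean zero. For $K=I$ this is because $2\mp x=|1\mp z|^2$.

Suppose the exponents of $d'$ are at least those of $d$. Then $\log(w_{d'}/w_d)$ is bounded above, continuous away from $\pm1$, and of mean zero. So it has continuous majorants of arbitrarily small mean. Lemma 7 gives $A(w_{d'}M_\kappa)\le A(w_dM_\kappa)$ a.s.

On the other hand, $E_n(|P|^2m)\ge E_{n+\deg P}(m)$ for every monic polynomial $P$. Take $P=(z-1)^l$ on $\mathbb T$, or $P=(z^2-1)^l$ on $I$. Then $|P|^2w_d$ is again an admissible weight. For any admissible $d,d'$ and large $l$,
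$$A(w_dM_\kappa)\le A(|P|^2w_dM_\kappa)\le A(w_{d'}M_\kappa).$$
By symmetry, equality holds a.s. We may therefore choose $d$ as we like.

**Step 2: $\kappa>1$.** Take $d=0$ and put $g=1/\kappa$. Resampling finitely many of the Gaussians defining $X$ multiplies $m$ by $e^\phi$, where $\phi$ is a trigonometric polynomial of mean zero. By Lemma 7, applied in both directions, this leaves $A(m)$ a.s. unchanged. By the zero–one law $A(m)$ is constant, so it equals $\mathbb EY/\mathbb E\Pi$.

On $\mathbb T$ we have $\mathbb EY=1$ and $\mathbb E\Pi=\Gamma(1-g)$. On $I$ we have $\mathbb EY=4/\pi$. Lemma 4 and the duplication formula give
$$\begin{aligned}\mathbb E\Pi&=\lim_n\,(2n)^{-g}\prod_{j=1}^n\frac{(j+\frac g2)(j+\frac{1+g}2)(j+\frac12)}{j\,(j-g)(j+1+g)}\\&=\frac{2^{-g}\,\Gamma(1-g)\Gamma(2+g)}{\Gamma(1+\frac g2)\Gamma(\frac{3+g}2)\Gamma(\frac32)}=\frac4\pi\,\Gamma(1-g).\end{aligned}$$
In both cases $A(m)=1/\Gamma(1-g)$. The theorem is now proved for $\kappa>1$.

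**Step 3: $\kappa<1$ and $K=\mathbb T$.** Take $d=0$. By Step 2,
$$\mathbb E\,G_\kappa(1)^{q/\kappa}=\Gamma(1-\kappa)^{-q/\kappa}\,\Gamma(1-q).$$
So (11) gives $\mathbb EY^q=\Gamma(1-q/\kappa)=\mathbb E\Pi^q$. By (13), $\mathbb EA(m)^q=1$ for all good $q$. Choose $q$ so that $q$ and $2q$ are both good. Then $A(m)^q$ has mean one and variance zero, so $A(m)=1$.

**Step 4: $\kappa<1$ and $K=I$.** For any $\kappa>0$, let $d_\kappa$ be the parameter $a=b=-(1+1/\kappa)/2$. It satisfies $\kappa d_\kappa=d_{1/\kappa}$.

Under $V(\kappa,0,d_\kappa)$ we have $1-\zeta_k^2\sim\mathrm{Beta}(r_k,\frac12)$, where $2r_k=\kappa k+1$ for odd $k$ and $2r_k=\kappa k$ for even $k$. For $q<0$, Malmstén's formula for $\log\Gamma$ gives
$$\log\mathbb E(1-\zeta_k^2)^{-q}=\int_0^\infty(e^{2q\tau}-1)\frac{e^{-2r_k\tau}}{1+e^{-\tau}}\frac{d\tau}\tau.$$
Moreover,
$$\frac{e^{-2r_k\tau}}{1+e^{-\tau}}=\mathbf 1_{\{k\text{ even}\}}\,e^{-\kappa k\tau}+\frac{(-1)^{k-1}e^{-\kappa k\tau}}{e^\tau+1}.$$
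For $k=2j$, the first summand contributes $\log\frac{\kappa j}{\kappa j-q}$. Summing over $k$ gives
$$\mathbb E\Pi^q=2^{-q/\kappa}\,\Gamma(1-q/\kappa)\,e^{J_\kappa(q)},\qquad J_\kappa(q)=\int_0^\infty\frac{e^{2q\tau}-1}{(e^{\kappa\tau}+1)(e^\tau+1)}\frac{d\tau}{\tau}.$$
Rescaling $\tau$ shows that $J_{1/\kappa}(q/\kappa)=J_\kappa(q)$.

Now let $\kappa<1$ and $d=d_\kappa$. The theorem for $1/\kappa>1$ gives
$$\mathbb E\,G_\kappa(w_{\kappa d})^{q/\kappa}=\Gamma(1-\kappa)^{-q/\kappa}\,2^{-q}\,\Gamma(1-q)\,e^{J_\kappa(q)}.$$
By (11), $\mathbb EY^q=2^{-q}\,\Gamma(1-q/\kappa)\,e^{J_\kappa(q)}$. By (13), $\mathbb EA(m)^q=2^{(1/\kappa-1)q}$ for good $q$. As in Step 3, $A(m)=2^{1/\kappa-1}$. ∎

## 7. The critical case

Fix $d$ admissible for $\kappa=1$, and let $\kappa\downarrow1$. By the subcritical case, $\hat m_\kappa=(1-1/\kappa)^{-1}w_dM_\kappa$ has the law of $\Pi\nu/\Gamma(2-1/\kappa)$, where $\nu\sim V(\kappa,0,d)$.

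The law of $(\zeta_1,\dots,\zeta_n,\Pi_n)$ is continuous in $\kappa$. By (9) with $q=-1$ and $q=-2$, we have $\Pi_n/\Pi\to1$ in $L^2$, uniformly for $\kappa$ near $1$. So $\hat m_\kappa$ converges in law, in the weak topology on $K$, to $\Pi\nu$ with $\nu\sim V(1,0,d)$.

No mass escapes to $K\setminus K^\circ$. To see this, choose $d'$, still admissible for $\kappa=1$, whose exponents are smaller than those of $d$ by some $\epsilon>0$. The $\hat m_\kappa$-mass of the $r$-neighbourhood of $K\setminus K^\circ$ is at most
$$c\,r^\epsilon\,(1-1/\kappa)^{-1}M_\kappa(w_{d'}).$$
The variables $(1-1/\kappa)^{-1}M_\kappa(w_{d'})$ are tight, by the previous paragraph applied to $d'$.

By (F2), $\hat m_\kappa\to w_dM_1$ vaguely on $K^\circ$. Hence $w_dM_1$ has the law of $\Pi\nu$. Since $\Pi$ is a measurable function of $\nu$, this gives both (i) and (ii). Lemma 4 gives (iii). The theorem is proved. ∎

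## 8. Proofs of the corollaries

**Corollary A.** For $\delta=0$ the $\zeta_k$ are independent and rotation invariant. By (2), the $\alpha_{k-1}$ have the same joint law. So $V(\beta/2,0,0)$ is the law of $\mu^\beta$, and the first claim is (i).

Given $G_\kappa$, the atom sizes form a Poisson process of intensity $G_\kappa(1)\,\kappa\eta^{-1-\kappa}d\eta$. After ranking and normalizing, they have law $\mathrm{PD}(\kappa,0)$, whatever the value of $G_\kappa(1)$ [PY]. Their positions are independent marks with law $G_\kappa/G_\kappa(1)$. By (i) applied to $1/\kappa$, this last measure has the law of $\mu^{4/\beta}$. ∎

**Corollary B.** In the coordinate $y=\tan(\omega/2)$, the circle field has covariance
$$-2\log(2|y-y'|)+\log(1+y^2)+\log(1+y'^2).$$
Let $B_L$ be its average against the arcsine law on $[-L,L]$. Subtracting $B_L$ leaves a field on $[-L,L]$ with covariance $-2\log(2|y-y'|/L)$. This is the field on $I$ dilated by $L/2$.

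Hence on $[-L,L]$ the measure $G_g^{\mathbb R}$ equals $\frac12L^{1+g}e^{\sqrt gB_L}$ times the dilated interval chaos. This identity passes to the limit $g=1$. In the Poisson construction, multiplying the intensity by a constant has the same effect in law as rescaling all atom sizes. So for every $\kappa$, the normalization of
$$(1-y^2/L^2)^a\,\mathbf 1_{[-L,L]}\,M^{\mathbb R}_\kappa$$
has law $V(\kappa,0,(a,a))$, dilated by $L/2$.

Take $L^2=2\kappa a\to\infty$. The weights converge to $e^{-y^2/2\kappa}$ and are bounded by it. Since $G^{\mathbb R}_g([-L,L])=O(L^4)$, the measure $e^{-y^2/2\kappa}M_\kappa^{\mathbb R}$ a.s. has finite exponential moments. For $\kappa<1$ this uses the Poisson exponential formula. Thus all moments, and hence all Jacobi coefficients, converge a.s. to those of its normalization, which is determined by its moments.

Before dilation, the Jacobi coefficients are given by the Geronimus relations [KN, §2], with $\zeta_0=-1$:
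$$\mathsf b_j=(1-\zeta_{2j-2})\zeta_{2j-1}-(1+\zeta_{2j-2})\zeta_{2j-3},\qquad \mathsf a_j^2=(1-\zeta_{2j-2})(1-\zeta_{2j-1}^2)(1+\zeta_{2j}).$$
By (3), the variables $L\zeta_{2j-1}$ and $\kappa a(1+\zeta_{2j})$ converge jointly in law to independent $N(0,1)$ and $\mathrm{Gamma}(\kappa j)$ variables. Therefore $L\mathsf b_j/2\Rightarrow N(0,1)$ and $L\mathsf a_j/2\Rightarrow\chi_{\beta j}/\sqrt2$, jointly and with independent limits. ∎
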